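\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\rHH}{\overline{\mathrm{HH}}}
\newcommand{\rHC}{\overline{\mathrm{HC}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Res}{\mathrm{Res}}
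\newcommand{\cy}{\mathrm{cyc}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}

\begin{document}
\title{Potentials and quasi-homogeneous flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The contraction algebra $\La$ of a smooth threefold flop $Y\to\Spec R$ is the Jacobi algebra of a potential $w$. We prove that the class $[w]$ in the zeroth Hochschild homology of $\La$ is the de Rham class of the holomorphic volume form. More precisely, the Connes operator of $\La$ extends the complex of reflexive differential forms on $R$ to an exact sequence, in which the volume form is sent to $[w]$. It follows that $[w]$ vanishes if and only if $R$ is quasi-homogeneous, as conjectured by Hua and Zhou. We also show that every potential with Jacobi algebra $\La$ comes from a volume form, and that these potentials have exactly $\mu-\tau$ moduli, where $\mu$ and $\tau$ are the Milnor and Tjurina numbers of $R$. These results hold for every isolated threefold hypersurface singularity with a cluster-tilting module. As an application, Reid's pagodas and Laufer's flops are the only quasi-homogeneous simple flops.
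\end{abstract}

\maketitle

\section{Introduction}

Flops are the surgeries that connect the minimal models of an algebraic variety. Locally, a flop of a smooth complex threefold is described by a \emph{formal flopping contraction} $f:Y\to\Spec R$. Here $R=\CC[[x_1,\ldots,x_4]]/(g)$ is an isolated hypersurface singularity, and the reduced exceptional fiber is a union of $t$ smooth rational curves. The flop is \emph{simple} if $t=1$. Donovan and Wemyss \cite{DW} attached to $f$ a finite dimensional algebra $\La$, its \emph{contraction algebra}. Hua and Keller \cite{HK} proved that $R$ is determined by $\La$ together with one more datum, and Jasso, Keller and Muro \cite{JKM} showed that $\La$ alone suffices. Brown and Wemyss \cite{BW} have since used this to classify simple flops.

The additional datum comes from the Calabi--Yau structure. By a theorem of Van den Bergh \cite{VdB15}, a volume form on $Y$ presents $\La$ as the Jacobi algebra of a potential $w$, and $w$ has a class $[w]\in\HH_0(\La)=\La/[\La,\La]$. Its commutative analogue is the class of $g$ in the Milnor algebra. By a theorem of K.~Saito \cite{Saito}, the latter vanishes exactly when $R$ is \emph{quasi-homogeneous}, that is, can be defined by a weighted homogeneous polynomial with positive weights. Two problems about $[w]$ are left open in \cite{HK}:
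\begin{enumerate}
\item[$(1)$] Find the geometric meaning of $[w]$, and its dependence on the volume form.
\item[$(2)$] Prove that $[w]=0$ if and only if $R$ is quasi-homogeneous.
\end{enumerate}
For simple flops, $(2)$ is a conjecture of Hua and Zhou (see \cite{HZ1} and \cite[Section 4.2]{HK}).

We solve both problems, and not only for flops. Let $R$ be an isolated threefold hypersurface singularity with a noncommutative crepant resolution $A=\End_R(R\oplus N)$, and let $\La$ be the stable endomorphism algebra of $N$. This allows surfaces to be contracted, as happens for the cone over a smooth cubic surface. Write $\Om^{[n]}$ for the module of reflexive $n$-forms on $R$. A \emph{volume form} is a generator of $\omega_R=\Om^{[3]}$. Let $\rHH_0(\La)$ be the quotient of $\HH_0(\La)$ by the span of the idempotents, let $B$ be the Connes operator, and put
\[
K(\La)=\ker\big(B:\rHH_0(\La)\to\HH_1(\La)\big).
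\]
Denote by $\mu$ and $\tau$ the Milnor and Tjurina numbers of $R$. The answer to $(1)$ is:

\begin{maintheorem}[Theorem \ref{thm:sequence}]\label{thmA}
There is a canonical exact sequence
\[
0\to\CC\to R\xrightarrow{d}\Om^{[1]}\xrightarrow{d}\Om^{[2]}\xrightarrow{d}\omega_R
\xrightarrow{\sigma}\rHH_0(\La)\xrightarrow{B}\HH_1(\La)\to0 .
\]
The map $\sigma$ sends a volume form to the class $[w]$ of its potential. The space $V=\omega_R/d\Om^{[2]}\cong K(\La)$ has dimension $\mu-\tau$.
\end{maintheorem}

Thus $[w]$ is the obstruction to writing the volume form as the differential of a $2$-form. In the next two theorems, a \emph{potential for $\La$} is any potential of order at least three with Jacobi algebra $\La$. It is not assumed to come from geometry. The answer to $(2)$ is:

\begin{maintheorem}[Theorems \ref{thm:qh} and \ref{thm:graded}]\label{thmB}
The following are equivalent.
\begin{enumerate}
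\item[$(1)$] $R$ is quasi-homogeneous.
\item[$(2)$] Some, or equivalently every, volume form is exact.
\item[$(3)$] $[w]=0$ for some, or equivalently every, potential $w$ for $\La$.
\item[$(4)$] All potentials for $\La$ are right equivalent.
\end{enumerate}
For a flop, they are also equivalent to each of the following.
\begin{enumerate}
\item[$(5)$] $\La$ is the Jacobi algebra of a weighted homogeneous potential with positive weights.
\item[$(6)$] $\La$ has a nonnegative grading whose degree zero part is semisimple.
\end{enumerate}
\end{maintheorem}

When these conditions fail, the potential carries more information than its Jacobi algebra. The difference is measured by the de Rham class of the volume form.

\begin{maintheorem}[Theorem \ref{thm:moduli}]\label{thmC}
Every potential for $\La$ is right equivalent to the potential of a volume form. If $R$ is not quasi-homogeneous, the right equivalence classes of potentials for $\La$ are in bijection with $(V\setminus H)/G$, where $H\subset V$ is a hyperplane and $G$ is a finite group acting linearly on $V$. In particular, they have $\mu-\tau$ moduli.
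\end{maintheorem}

The number $\mu-\tau$ is unbounded among flops (Example \ref{ex:cA}). For flops we also obtain the formulas
\[
\mu=2\dim\HH_0(\La)-t,\qquad \tau=\dim\HH_0(\La)+\dim\HH_1(\La)
\]
(Proposition \ref{prop:numbers}). Finally, Theorem \ref{thmB} decides whether a flop is quasi-homogeneous without any knowledge of the equation $g$.

\begin{maintheorem}[Theorem \ref{thm:simple}]\label{thmD}
A simple flop is quasi-homogeneous if and only if it is one of Reid's pagodas or one of Laufer's flops. In particular, no simple flop of length at least three is quasi-homogeneous.
\end{maintheorem}

Here is the idea of the proofs. A trace map splits the complex $(\HH_*(A),B)$ into the complex of reflexive forms and the two-term complex $\HH_0(\La)\to\HH_1(\La)$. The reduced periodic cyclic homology of $A$ vanishes, so the cohomologies of the two pieces must cancel, and the map which cancels them is $\sigma$. To treat arbitrary potentials, we show that every derivation of $\La$ lifts to $A$.

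Several ingredients are due to others. Van den Bergh \cite{VdB15} used the vanishing of periodic cyclic homology to construct potentials, and Hua and Keller \cite[Section 4.5]{HK} expressed $[w]$ through the periodicity operator. The link between quasi-homogeneity and the Poincar\'e lemma goes back to \cite{Saito}. The appearance of $\mu-\tau$ in the de Rham theory of a resolution is known from work of Steenbrink \cite{St} and of Friedman and Laza \cite{FL}; what is new here is its identification with an invariant of $\La$. Hua and Zhou \cite{HZ2} proved that a Jacobi-finite potential on one vertex with $[w]=0$ is weighted homogeneous in suitable coordinates, and we follow their use of the Jordan decomposition. Karmazyn and Pan \cite{KP} computed $\dim\HH_0(\La)$ for simple flops by a different method.

Theorem \ref{thmB} requires a correction to one statement of \cite{HK}, explained in Remark \ref{rem:correction}. We do not address the contractibility conjecture of \cite{HK}, and we do not determine whether the group $G$ is induced by automorphisms of $R$.

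Section \ref{sec:pre} collects background on differential forms, noncommutative resolutions and potentials. In Section \ref{sec:CY} we compute the Hochschild homology of $A$ and prove Theorem \ref{thmA}. Section \ref{sec:pot} contains the proofs of Theorem \ref{thmC} and of the first part of Theorem \ref{thmB}. The results specific to flops are proved in Section \ref{sec:flops}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and conventions}
The ground field is $k=\CC$. Unless they are said to be of finite type, algebras are pseudo-compact. Tensor products over $k$ are completed, and ideals and commutator subspaces are closed. Derivations, differential forms, and Hochschild and cyclic homology are continuous, as in \cite{VdB15}. We write $\rHH$ and $\rHC$ for homology reduced with respect to the semisimple part, and $I,S,B$ for the maps in the Connes exact sequence \cite{Loday}. The operator $BI:\HH_n\to\HH_{n+1}$ is also written $B$.

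We will often use that, in characteristic zero, a derivation of a finite dimensional algebra preserves the radical. A derivation preserving the radical of a pseudo-compact algebra $E$ has a Jordan decomposition and an exponential, which are computed in the finite dimensional quotients $E/\mathrm{rad}^nE$.

\subsection{Differential forms on hypersurfaces}
Let $P=k[[x_1,\ldots,x_4]]$, let $g\in P$ have order at least two and an isolated critical point, and put $R=P/(g)$. Let $\fm$ be the maximal ideal of $R$, let $\KK$ be its field of fractions, and let $U$ be its punctured spectrum. By \cite{Saito} and finite determinacy, $R$ is quasi-homogeneous if and only if $g$ lies in its Jacobian ideal, that is, if and only if $\mu=\tau$.

We regard $\Om^{[n]}=H^0(U,\Om^n)$ as a submodule of $\Om^n_R\ot_R\KK$. It is the reflexive hull of the module $\Om_R^n$ of K\"ahler forms. The module $\omega_R=\Om^{[3]}$ is free on the residue $\Res(dx/g)$, where $dx=dx_1\wedge\cdots\wedge dx_4$. An element of $\omega_R$ is \emph{exact} if it lies in $d\Om^{[2]}$.

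\begin{lemma}\label{lem:forms}
We have $\Om^1_R=\Om^{[1]}$. The map $\Om^2_R\to\Om^{[2]}$ is injective with cokernel of dimension $\tau$, and $\omega_R/d\Om^2_R$ has dimension $\mu$.
\end{lemma}
\begin{proof}
The Jacobian ideal has grade three in $R$. Hence, for $n\leq 3$, multiplication by $dg$ gives a free resolution
\[
0\to R\to\Om^1_P\ot_PR\to\cdots\to\Om^n_P\ot_PR\to\Om^n_R\to0 .
\]
So $\Om^1_R$ has depth at least two and $\Om^2_R$ has depth at least one. The quotient $\Om^{[2]}/\Om^2_R=H^1_\fm(\Om_R^2)$ is dual to $\Ext^2_R(\Om^2_R,R)$, which by the resolution is the Tjurina algebra.

The residue identifies $\omega_R$ with $\Om^4_P/g\Om^4_P$, and a K\"ahler $3$-form $\beta$ with $dg\wedge\beta$. Therefore $\omega_R/d\Om_R^2=H''/gH''$, where $H''=\Om^4_P/dg\wedge d\Om_P^2$ is the Brieskorn lattice. This lattice is free of rank $\mu$ over $k[[g]]$ by \cite{Br,Seb}; see \cite[Section 3]{Br} for the comparison of formal and convergent forms.
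\end{proof}

\begin{lemma}\label{lem:exact}
If some volume form is exact, then $R$ is quasi-homogeneous. Thus $d\Om^{[2]}\subset\fm\omega_R$ whenever $R$ is not quasi-homogeneous.
\end{lemma}
\begin{proof}
Let $\eta=d\beta$ be a volume form. We can write $\beta=i_v\eta$ for a derivation $v$ of $R$, and then $L_v\eta=\eta$. Lift $v$ to $P$, so that $v(g)=ag$ for some $a\in P$. Differentiating this equation shows that $v$ induces a derivation of the Tjurina algebra. Hence $v$ preserves the maximal ideal of $P$. Since
\[
L_v\Res(dx/g)=(\operatorname{div}v-a)\Res(dx/g),
\]
and $L_v$ is the identity on $\omega_R/\fm\omega_R$, we obtain $(\operatorname{div}v)(0)-a(0)=1$.

If $a(0)\neq0$, then $g$ lies in its Jacobian ideal and we are done. Suppose that $a(0)=0$. The semisimple part $v_s$ of $v$ preserves the ideal $(g)$, which has a generator that is an eigenvector of $v_s$ with eigenvalue $a(0)$. So we may assume that $v_s(g)=0$. The partial derivatives $g_i$ of $g$ form a regular sequence, whence $v_s=\sum_{i<j}c_{ij}(g_i\partial_j-g_j\partial_i)$ for some $c_{ij}\in P$. The divergence of such a vector field lies in the Jacobian ideal and so vanishes at the origin. But the value of the divergence at the origin is the trace of the linear part, which is the same for $v$ and $v_s$ and equals $1$. This is a contradiction.
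\end{proof}

\subsection{Noncommutative crepant resolutions}\label{ss:nccr}
Let $M=R\oplus N_1\oplus\cdots\oplus N_t$ be a sum of pairwise non-isomorphic indecomposable maximal Cohen--Macaulay $R$-modules. We assume throughout that $A=\End_R(M)$ is a noncommutative crepant resolution, that is, a maximal Cohen--Macaulay $R$-module of global dimension three. Equivalently, $M$ is cluster-tilting \cite{Iyama}. In particular $\Ext^1_R(M,M)=0$. Let $e=e_0,e_1,\ldots,e_t$ be the idempotents of the summands, and put
\[
\wt l=ke_0\times\cdots\times ke_t,\qquad l=\wt l/ke,\qquad \fa=AeA,\qquad\La=A/\fa .
\]
The algebra $\La$ is finite dimensional. The algebra $A^e=A\ot A^{op}$ is finite over $R^e=R\ot R$ and hence noetherian.

The algebra $A$ is bimodule 3-Calabi--Yau \cite[Section 3.1]{HK}. So for finitely generated $A^e$-modules $E$ we have natural isomorphisms
\begin{equation}\label{eq:duality}
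\HH_n(A,E)\cong\HH^{3-n}(A,E).
\end{equation}
In particular $\HH_n(A)=0$ for $n>3$, and $\HH_3(A)$ is free of rank one over the center $R$. Its generators are the Calabi--Yau structures on $A$.

If $f:Y\to\Spec R$ is a formal flopping contraction with $Y$ smooth and exceptional curves $C_1,\ldots,C_t$, we take $M=f_*\cT$, where $\cT$ is Van den Bergh's tilting bundle \cite{VdB04}. Then $\La$ is the contraction algebra. As $f$ is small, $\Om^{[n]}=H^0(Y,\Om^n_Y)$. For $i\neq j$, the quiver of $\La$ has one arrow from $i$ to $j$ if $C_i$ meets $C_j$, and none otherwise \cite[Theorem 2.15]{We}.

\subsection{Potentials}\label{ss:potentials}
Let $Q$ be the quiver of $\La$, let $F$ be its complete path algebra, and let $\fn$ be the ideal generated by the arrows. Fix a presentation $\La=F/J$ of $l$-algebras, with $J\subset\fn^2$. A \emph{potential} is an element of $F_\cy=F/[F,F]$ involving only cycles of length at least three. Two potentials are \emph{right equivalent} if an $l$-algebra automorphism of $F$ takes one to the other. We write $\partial_\alpha$ for the cyclic derivative with respect to an arrow $\alpha$.

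\begin{definition}
Let $\cL$ be the vector space of potentials $u$ with $\partial_\alpha u\in J$ for all $\alpha$. We call $w\in\cL$ a \emph{potential for $\La$} if the $\partial_\alpha w$ generate $J$. For $u\in\cL$, let $[u]$ be its class in $\HH_0(\La)$, and put
\[
\phi(u)=\sum_\alpha\alpha\ot\partial_\alpha u\ \in\ \fn/\fn^2\ot_l J/(\fn J+J\fn)=\Tor^\La_1(l,l)\ot_l\Tor_2^\La(l,l).
\]
\end{definition}

Any two surjections $F\to\La$ of $l$-algebras differ by an automorphism of $F$. We use this to regard any potential, together with an isomorphism of its Jacobi algebra with $\La$, as a potential for $\La$. The class $[w]$ is unchanged by this transport, and so is $\phi(w)$, by the cyclic chain rule \cite{DWZ}. The image of the radical in $\HH_0(\La)$ is a complement to $l$, so we lose nothing by viewing $[u]$ in $\rHH_0(\La)$.

\begin{lemma}\label{lem:calculus}
\begin{enumerate}
\item[$(1)$] We have $[u]\in K(\La)$ for all $u\in\cL$.
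\item[$(2)$] Every derivation of $\La$ acts by zero on $K(\La)$.
\item[$(3)$] Let $w$ be a potential for $\La$ and let $u\in\cL$ satisfy $[u]=0$. Then $u=\xi(w)$ for an $l$-linear derivation $\xi$ of $F$ preserving $\fn$ and $J$, and $\phi(u)=\xi\cdot\phi(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $B[u]=[1\ot u]=\sum_\alpha[\partial_\alpha u\ot\alpha]=0$, which proves $(1)$. A derivation $\delta$ acts on $\HH_0(\La)$ as the composite of $B$ with the map $[a\ot b]\mapsto[a\delta(b)]$, which proves $(2)$.

In $(3)$, the potential $u$ lies in the image of $J$ in $F_\cy$. This image consists of the sums $\sum_\alpha\xi_\alpha\partial_\alpha w$, where $\xi_\alpha\in F$ has the same endpoints as $\alpha$; these sums form a closed subspace by linear compactness. So $u=\xi(w)$, where $\xi(\alpha)=\xi_\alpha$. The Leibniz rule gives
\begin{equation}\label{eq:chain}
\partial_\beta u=\xi(\partial_\beta w)+\sum_\alpha\Delta_\beta(\xi_\alpha,\partial_\alpha w),
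\end{equation}
where $\Delta_\beta(p,y)=\sum_{p=p'\beta p''}p''yp'$ for a path $p$. Hence $\xi(J)\subset J$. The induced derivation of $\La$ preserves the radical, so $\xi(\fn)\subset\fn$. Modulo $\fn J+J\fn$, only the linear parts of the $\xi_\alpha$ contribute to the last sum in \eqref{eq:chain}. It follows that $\phi(u)=\sum_\alpha\big(\alpha\ot\xi(\partial_\alpha w)+\xi(\alpha)\ot\partial_\alpha w\big)$.
\end{proof}

\begin{theorem}[Hua--Zhou {\cite[Theorem 3.5]{HZ1}}]\label{thm:MY}
Two potentials $w,w'$ for $\La$ are right equivalent if and only if some $l$-algebra automorphism of $\La$ takes $[w]$ to $[w']$.
\end{theorem}

Let $\wt Q$ be the quiver of $A$. For a potential $W$ on $\wt Q$, the complete Ginzburg algebra $\fD(\wt Q,W)$ has generators $\alpha$, $\alpha^*$, $t_i$ in degrees $0$, $-1$, $-2$. Its differential sends $\alpha^*$ to $\partial_\alpha W$ and $\chi=\sum_it_i$ to $\sum_\alpha[\alpha,\alpha^*]$. So $\chi$ defines a class in $\rHC_2$.

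\begin{theorem}[Van den Bergh, Hua--Keller]\label{thm:VdB}
Let $\eta$ be a generator of $\HH_3(A)$. There are a potential $W$ and a quasi-isomorphism of $\wt l$-algebras $\fD(\wt Q,W)\to A$ under which $B\chi=\eta$. Moreover, $S\chi=[W]$ in $\rHH_0(A)$.
\end{theorem}

The first statement follows from \cite[Corollary 9.3]{VdB15} and the proof of \cite[Theorem 10.2.2]{VdB15}. This formulation, and the second statement, are in \cite[Section 4.5]{HK}, whose sign conventions we use. Deleting from $W$ the cycles through the vertex $0$ gives a potential $w$ for $\La$. We call it a \emph{potential of $\eta$}.

\section{Calabi--Yau structures and differential forms}\label{sec:CY}

\subsection{Hochschild homology of the resolution}
The inclusion $R=eAe\subset A$ induces maps $\iota:\HH_n(R)\to\HH_n(A)$.

\begin{lemma}\label{lem:corner}
The map $\iota$ has finite dimensional kernel and cokernel. It factors through a map $\HH_n(R)\to\HH_n(A,\fa)$, which is surjective for $n\leq1$.
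\end{lemma}
\begin{proof}
We first show that the surjection $Ae\ot_ReA=M\ot_RM^*\to\fa$ is injective. Since $R$ is a hypersurface, $M$ has a $2$-periodic complete free resolution $X_\bullet$. We have $M^*=\operatorname{coker}(X^*_{-2}\to X^*_{-1})$ and $\End_R(M)\subset M\ot_RX_0^*$. So the kernel in question is
\[
H^{-1}\Hom_R(X_\bullet,M)\cong H^1\Hom_R(X_\bullet,M)=\Ext^1_R(M,M)=0 .
\]

Let $Z_\bullet\to R$ be a resolution by finitely generated free $R^e$-modules. Then $E_\bullet=Ae\ot_RZ_\bullet\ot_ReA$ is a complex of projective $A^e$-modules with $H_0(E_\bullet)=\fa$. We have $A\ot_{A^e}E_\bullet=R\ot_{R^e}Z_\bullet$, and $\iota$ is induced by $E_\bullet\to\fa\subset A$. A projective resolution of $\fa$ is obtained from $E_\bullet$ by adding terms in degrees at least two. This gives the surjectivity for $n\leq 1$.

The map $E_\bullet\to A$ becomes a quasi-isomorphism after multiplication by $e$ on either side, because $Z_\bullet$ is a flat resolution of $R$ on either side. The homology modules of its cone are therefore finitely generated $\La$-bimodules, and so are finite dimensional. This proves the first statement.
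\end{proof}

\begin{prop}\label{prop:split}
There are canonical $R$-linear maps $\rho:\HH_n(A)\to\Om^{[n]}$ with $\rho B=d\rho$. Together with the projection $A\to\La$, they give isomorphisms
\[
\HH_n(A)\cong\Om^{[n]}\oplus\HH_n(\La)\quad(n=0,1),\qquad \HH_n(A)\cong\Om^{[n]}\quad(n=2,3).
\]
Moreover, the map $\HH_2(A)\to\HH_2(A,\La)$ is surjective.
\end{prop}
\begin{proof}
Choose a basis of $M\ot_R\KK$ consisting of $1\in R$ and of elements of the other summands. Then $A$ is an algebra of matrices with entries in $h^{-1}R$, for some nonzero $h\in R$. Put
\[
\rho(a_0\ot\cdots\ot a_n)=\frac1{n!}\operatorname{tr}(a_0\,da_1\wedge\cdots\wedge da_n).
\]
This map is continuous with values in the finitely generated module $h^{-2n-1}\Om^{[n]}$, so it extends to the completed tensor product. It is the composite of the generalized trace and the Hochschild--Kostant--Rosenberg (HKR) map. Hence it kills boundaries and satisfies $\rho B=d\rho$ \cite[Chapters 1 and 2]{Loday}.

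The composite $\rho\iota$ is induced by the HKR map $\HH_n(R)\to\Om^n_R$. The HKR map is surjective, and it is bijective for $n\leq1$. Its kernel has finite length. Indeed, we may take $g$ to be a polynomial, and then $\HH_n(R)$ is the completion of $\HH_n(k[x_1,\ldots,x_4]/(g))$, to which the HKR theorem applies at smooth points. By Lemma \ref{lem:corner}, it follows that $\rho$ maps $\HH_n(A)$ into $\Om^{[n]}$ with kernel and cokernel of finite length. It also follows that $\rho$ is determined by $\rho\iota$, so it is independent of the basis.

To prove that $\rho$ is bijective for $n=2,3$, it now suffices to show that $\HH_n(A)$ has depth at least two. This is clear for $\HH_3(A)\cong R$. By \eqref{eq:duality} there is an exact sequence
\[
0\to A/R\to\operatorname{Der}(A)\to\HH_2(A)\to0 .
\]
The module $A/R$ has depth three, since the trace splits off $R$. The module $\operatorname{Der}(A)=\Hom_{A^e}(\ker(A^e\to A),A)$ is the kernel of a map between finite direct sums of copies of $A$, so it has depth at least two. By the depth lemma, so does $\HH_2(A)$.

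Let $n\leq1$. By Lemma \ref{lem:forms}, $\rho\iota$ is bijective. By Lemma \ref{lem:corner}, the map $\HH_n(A,\fa)\to\HH_n(A)$ is then injective, and $\rho$ maps its image bijectively to $\Om^{[n]}$. The long exact sequence of $0\to\fa\to A\to\La\to0$ gives
\[
\HH_n(A)\cong\Om^{[n]}\oplus\HH_n(A,\La)\qquad(n=0,1),
\]
and it shows that $\HH_2(A)\to\HH_2(A,\La)$ is surjective.

It remains to see that $\HH_n(A,\La)\to\HH_n(\La)$ is bijective for $n\leq1$. This is clear for $n=0$. For $n=1$, the dual map is $\HH^1(\La,D\La)\to\HH^1(A,D\La)$, where $D\La=\Hom_k(\La,k)$. It is bijective because every derivation from $A$ to a $\La$-bimodule vanishes on $\fa^2=\fa$.
\end{proof}

From now on we identify $\HH_3(A)$ with $\omega_R$ by $\rho$. Calabi--Yau structures on $A$ are then the same as volume forms.

\begin{corollary}\label{cor:lift}
Every $l$-linear derivation of $\La$ is induced by an $\wt l$-linear derivation of $A$.
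\end{corollary}
\begin{proof}
By Proposition \ref{prop:split} and \eqref{eq:duality}, the map $\HH^1(A,A)\to\HH^1(A,\La)$ is surjective. Inner derivations lift, so the given derivation has a lift $D$. The restriction of $D$ to $\wt l$ has values in $\fa$. As $\wt l$ is separable, this restriction is the commutator with some $a\in\fa$. Subtracting the corresponding inner derivation from $D$ gives the result.
\end{proof}

\subsection{The de Rham class of a potential}
\begin{theorem}\label{thm:sequence}
There is a canonical exact sequence
\[
0\to k\to R\xrightarrow{d}\Om^{[1]}\xrightarrow{d}\Om^{[2]}\xrightarrow{d}\omega_R
\xrightarrow{\sigma}\rHH_0(\La)\xrightarrow{B}\HH_1(\La)\to0 .
\]
If $w$ is a potential of the volume form $\eta$, then $\sigma(\eta)=[w]$. The space $V=\omega_R/d\Om^{[2]}\cong K(\La)$ has dimension $\mu-\tau$.
\end{theorem}
\begin{proof}
By Goodwillie's theorem \cite{Go}, the reduced periodic cyclic complexes of the algebras $A/\mathrm{rad}^nA$ are acyclic. They form an inverse system with surjective transition maps, whose limit is the corresponding complex for $A$. So the reduced periodic cyclic homology of $A$ vanishes.

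Since $\HH_n(A)=0$ for $n>3$, the map $S:\rHC_{n+2}(A)\to\rHC_n(A)$ is bijective for $n\geq3$. Hence $\rHC_n(A)=0$ for $n\geq3$. The Connes sequence now shows that $B:\rHC_2(A)\to\HH_3(A)$ is bijective, and it gives the exact sequence
\[
0\to\rHC_1\xrightarrow{B}\HH_2\xrightarrow{I}\rHC_2\xrightarrow{S}\rHH_0\xrightarrow{B}\HH_1\xrightarrow{I}\rHC_1\to0 ,
\]
where all groups are those of $A$. Joining the two ends, we obtain a periodic exact sequence
\begin{equation}\label{eq:periodic}
\cdots\to\rHH_0\xrightarrow{B}\HH_1\xrightarrow{B}\HH_2\xrightarrow{B}\HH_3\xrightarrow{SB^{-1}}\rHH_0\to\cdots .
\end{equation}

The isomorphism $\HH_0(A)\cong R\oplus\HH_0(\La)$ sends $e$ to $(1,0)$ and $e_i$ to $(\operatorname{rank}N_i,e_i)$ for $i\geq 1$. So $\rHH_0(A)\cong R/k\oplus\rHH_0(\La)$. By Proposition \ref{prop:split}, the complex $(\rHH_*(A),B)$ is the direct sum of
\[
R/k\to\Om^{[1]}\to\Om^{[2]}\to\omega_R\qquad\text{and}\qquad\rHH_0(\La)\to\HH_1(\La).
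\]
As $d$ is injective on $R/k$, the map $SB^{-1}$ has values in the summand $\rHH_0(\La)$. We call it $\sigma$. The required exactness then follows from \eqref{eq:periodic}. By Theorem \ref{thm:VdB} we have $SB^{-1}\eta=S\chi=[W]$, and the component of $[W]$ in $\rHH_0(\La)$ is $[w]$.

To compute the dimension, note that a closed reflexive $2$-form lies in $d\Om^{[1]}=d\Om^1_R$, and so is a K\"ahler form. Therefore the sequence
\[
0\to\Om^{[2]}/\Om^2_R\xrightarrow{d}\omega_R/d\Om_R^2\to V\to0
\]
is exact, and $\dim V=\mu-\tau$ by Lemma \ref{lem:forms}.
\end{proof}

\section{Potentials and singularities}\label{sec:pot}

\subsection{Classification of potentials}
Theorem \ref{thm:sequence} shows that the class of any potential for $\La$ is the image of a $3$-form. We must show that this form can be chosen to be a volume form. We will detect its value at the singular point by the tensor $\phi$.

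\begin{lemma}\label{lem:kappa}
There is a linear map $\kappa:\omega_R\to\Tor_1^\La(l,l)\ot_l\Tor_2^\La(l,l)$ such that
\begin{enumerate}
\item[$(1)$] $\kappa$ vanishes on $\fm\omega_R$;
\item[$(2)$] $\kappa$ commutes with the $\wt l$-algebra automorphisms of $A$;
\item[$(3)$] $\kappa(\eta)=\phi(w)$ whenever $w$ is a potential of the volume form $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $T_n=\Tor^A_n(\wt l,\wt l)$. Let $\kappa$ be the composite
\[
\HH_3(A)\to\HH_3(A,\wt l)=\bigoplus_ie_iT_3e_i\to T_1\ot_{\wt l}T_2\to\Tor_1^\La(l,l)\ot_l\Tor_2^\La(l,l),
\]
where the middle map is a component of the coproduct dual to the Yoneda product. Property $(1)$ holds because $\fm$ annihilates $\wt l$, and $(2)$ holds by naturality.

For $(3)$, we compute with the model $\fD(\wt Q,W)$ of Theorem \ref{thm:VdB}. It is minimal, so its generators $\alpha$, $\alpha^*$, $t_i$ are bases of $T_1$, $T_2$, $T_3$, and the coproduct is the quadratic part of the differential. The class $\eta=B\chi$ is represented by the noncommutative de Rham differential of $\chi$ (see \cite[Section 4.1]{HK}), so its image in $T_3$ is $\sum_it_i$. Up to a universal sign, which we absorb into $\kappa$, this is sent to $\sum_\alpha\alpha\ot\alpha^*$. Finally, under the identification of $T_2$ with the space of minimal relations, $\alpha^*$ is the class of $\partial_\alpha W$. Projecting to $\La$ gives $\phi(w)$.
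\end{proof}

\begin{prop}\label{prop:geometric}
Suppose that $R$ is not quasi-homogeneous. For every potential $w$ for $\La$, there is a volume form $\eta$ with $\sigma(\eta)=[w]$. In particular $[w]\neq0$.
\end{prop}
\begin{proof}
We first show that $\phi(u)=0$ for every $u\in\cL$ with $[u]=0$. Fix a volume form $\eta_0$ and a potential $w_0$ of $\eta_0$. By Lemma \ref{lem:calculus}, we have $\phi(u)=\xi\cdot\phi(w_0)$ for a derivation $\xi$ which descends to $\La$. By Corollary \ref{cor:lift}, the induced derivation lifts to an $\wt l$-linear derivation $D$ of $A$. Let $v$ be the restriction of $D$ to the center $R$. As $\rho$ is canonical, $D$ acts on $\HH_3(A)=\omega_R$ by the Lie derivative $L_v$. Applying Lemma \ref{lem:kappa} to the automorphisms $\exp(sD)$ and differentiating at $s=0$, we obtain
\[
\phi(u)=D\cdot\kappa(\eta_0)=\kappa(L_v\eta_0)=\kappa(d\,i_v\eta_0).
\]
This is zero, since $d\Om^{[2]}\subset\fm\omega_R$ by Lemma \ref{lem:exact}.

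By Lemma \ref{lem:calculus} and Theorem \ref{thm:sequence}, we have $[w]=\sigma(\eta)$ for some $\eta\in\omega_R$. Write $\eta=\eta_1-\eta_2$ as a difference of two volume forms, and let $w_i$ be a potential of $\eta_i$. The first paragraph applies to $u=w-w_1+w_2$ and gives
\[
\phi(w)=\phi(w_1)-\phi(w_2)=\kappa(\eta).
\]
Since $K(\La)\neq0$, the quiver $Q$ has an oriented cycle, and so $J\neq0$. The $\partial_\alpha w$ generate $J$, so $\phi(w)\neq0$ by Nakayama's lemma. Hence $\eta\notin\fm\omega_R$, which means that $\eta$ is a volume form. It is not exact by Lemma \ref{lem:exact}, so $[w]\neq0$.
\end{proof}

Let $V^\circ\subset V$ be the set of classes of volume forms. If $R$ is quasi-homogeneous, then $V^\circ=V=0$. Otherwise, by Lemma \ref{lem:exact}, the image $H$ of $\fm\omega_R$ is a hyperplane in $V$, and $V^\circ=V\setminus H$. The algebraic group $\Aut_l(\La)$ acts on $V\cong K(\La)$. Its Lie algebra acts by zero, by Lemma \ref{lem:calculus}. So the action factors through the finite group $G$ of connected components.

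\begin{theorem}\label{thm:moduli}
The set $V^\circ$ is $G$-stable. Sending a volume form to its potential induces a bijection from $V^\circ/G$ to the set of right equivalence classes of potentials for $\La$.
\end{theorem}
\begin{proof}
The set of classes $[w]$ of potentials for $\La$ equals $\sigma(V^\circ)$. This follows from Theorem \ref{thm:sequence} and Proposition \ref{prop:geometric} if $R$ is not quasi-homogeneous, and from $K(\La)=0$ if it is. The set is stable under $\Aut_l(\La)$, because automorphisms of $\La$ lift to $F$. Now apply Theorem \ref{thm:MY}.
\end{proof}

\subsection{The conjecture of Hua and Zhou}
\begin{theorem}\label{thm:qh}
The following are equivalent.
\begin{enumerate}
\item[$(1)$] $R$ is quasi-homogeneous.
\item[$(2)$] Some, or equivalently every, volume form is exact.
\item[$(3)$] $[w]=0$ for some, or equivalently every, potential $w$ for $\La$.
\item[$(4)$] All potentials for $\La$ are right equivalent.
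\item[$(5)$] $K(\La)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Conditions $(1)$ and $(5)$ both say that $\mu=\tau$. If they hold, every volume form is exact by Theorem \ref{thm:sequence}, every class $[w]$ vanishes by Lemma \ref{lem:calculus}, and $(4)$ holds by Theorem \ref{thm:moduli}. If they fail, no volume form is exact by Lemma \ref{lem:exact}, no class $[w]$ vanishes by Proposition \ref{prop:geometric}, and $V^\circ/G$ is infinite.
\end{proof}

In particular, the vanishing of $[w]$ does not depend on the Calabi--Yau structure, as predicted in \cite[Section 4.2]{HK}. The potential itself does depend on it.

\begin{example}\label{ex:cA}
Let $n/2<a\leq n-2$, let $h=z^n+u^n+z^au^a$, and let $R=k[[x,y,z,u]]/(xy-h)$. The curve $h=0$ has $n$ smooth branches, so $R$ is the base of a smooth flop \cite{Katz}. The monomials $z^iu^j$ with $i,j\leq n-2$ form a basis of the Milnor algebra, in which $h=(1-2a/n)z^au^a$. Since $\mu-\tau$ is the dimension of the ideal generated by $h$, we get $\mu-\tau\geq(n-1-a)^2$. So the potentials for a single contraction algebra can have arbitrarily many moduli.
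\end{example}

\section{Quasi-homogeneous flops}\label{sec:flops}
In this section, $\La$ is the contraction algebra of a formal flopping contraction $f:Y\to\Spec R$ with $Y$ smooth.

\subsection{Positivity of weights}
Given weights $r_\alpha$ on the arrows of $Q$, the weight $r(p)$ of a path $p$ is the sum of the weights of its arrows. A potential is \emph{weighted homogeneous} if every cycle occurring in it has weight $1$. A cycle is \emph{simple} if it does not repeat a vertex.

Let $w$ be a potential with finite dimensional Jacobi algebra and let $c$ be a simple cycle. The complete path algebra of the subquiver $c$ is an infinite dimensional quotient of $F$, so some $\partial_\alpha w$ has nonzero image in it. In other words:
\begin{itemize}
\item[$(*)$] A cycle $\alpha q$ occurs in $w$, where $\alpha$ is an arrow and $q$ is a path of length at least two using only arrows of $c$.
\end{itemize}

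\begin{lemma}\label{lem:positive}
Let $w$ be a potential with Jacobi algebra isomorphic to $\La$. If $w$ is weighted homogeneous for some rational weights, then it is weighted homogeneous for some positive rational weights.
\end{lemma}
\begin{proof}
\emph{Loops have weight in $(0,1/2)$.} This step is Saito's argument. For each loop $x$, property $(*)$ gives a loop $y$ at the same vertex with $r_y+nr_x=1$ for some $n\geq2$. Let $m$ and $m'$ be the least and greatest weights of loops at this vertex. If $m\leq0$, then $m'\geq1-2m>0$, and so $m\leq1-2m'\leq4m-1$. This is impossible. So all these weights are positive, and $r_y+nr_x=1$ gives $r_x<1/2$.

\emph{Simple cycles of length two have weight in $(0,1)$.} The two arrows of such a cycle $c$ are the only arrows between its two vertices. So by $(*)$, either $c^n$ occurs in $w$ with $n\geq2$, or $xc^n$ occurs with $x$ a loop and $n\geq1$. In both cases $0<r(c)<1$.

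\emph{All cycles have positive weight.} Otherwise, let $c$ be a shortest cycle with $r(c)\leq0$. It is simple and has length at least three. Let $\alpha q$ be as in $(*)$, so that $r(\alpha q)=1$. If $\alpha$ belongs to $c$, then $\alpha q$ is a power of $c$ and has weight at most $0$. If $\alpha$ is a loop, then $r(\alpha q)<1/2$. So $\alpha$ joins two distinct vertices of $c$ and does not belong to $c$. These vertices divide $c$ into two paths $p$ and $p'$, where $\alpha p$ is a cycle and $p'$ is parallel to $\alpha$. The cycle $\alpha q$ is obtained by inserting copies of $c$ into $\alpha p$, so $r(\alpha p)\geq1$. By the previous step, $p$ has length at least two.

By Section \ref{ss:nccr}, there is an arrow $\bar\alpha$ opposite to $\alpha$. The cycle $\bar\alpha p'$ is shorter than $c$, so it has positive weight. Therefore
\[
r(\alpha p)=r(c)+r(\alpha\bar\alpha)-r(\bar\alpha p')<1,
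\]
which is a contradiction.

Finally, choose a rational $\varepsilon>0$ such that every simple cycle, and hence every cycle, has nonnegative weight for the weights $r_\alpha-\varepsilon$. For these weights, let $h(i)$ be the least weight of a path, possibly trivial, ending at $i$. For an arrow $\alpha:i\to j$ we then have $r_\alpha+h(i)-h(j)\geq\varepsilon$. These new weights are positive, and they give each cycle the same weight as $r$.
\end{proof}

\begin{theorem}\label{thm:graded}
The following are equivalent.
\begin{enumerate}
\item[$(1)$] $R$ is quasi-homogeneous.
\item[$(2)$] $\La$ is the Jacobi algebra of a weighted homogeneous potential with positive rational weights.
\item[$(3)$] $\La$ has a nonnegative grading whose degree zero part is semisimple.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume $(1)$ and let $w$ be a potential for $\La$. By Theorem \ref{thm:qh} and Lemma \ref{lem:calculus}, we have $w=\xi(w)$ for an $l$-linear derivation $\xi$ preserving $\fn$. The semisimple part $\xi_s$ also satisfies $\xi_s(w)=w$. After an automorphism of $F$, the arrows are eigenvectors of $\xi_s$, and $w$ is weighted homogeneous with the eigenvalues as weights. Applying a $\QQ$-linear map $\CC\to\QQ$ which fixes $1$ makes the weights rational. Now $(2)$ follows from Lemma \ref{lem:positive}.

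Clearing denominators shows that $(2)$ implies $(3)$. Under $(3)$, the space $\rHH_0(\La)$ is concentrated in positive degrees, so the Euler derivation acts injectively on it. It acts by zero on $K(\La)$ by Lemma \ref{lem:calculus}. Hence $K(\La)=0$, and $(1)$ follows from Theorem \ref{thm:qh}.
\end{proof}

\subsection{Milnor and Tjurina numbers}
\begin{prop}\label{prop:numbers}
We have $\HH_0(\La)\cong H^1(Y,\Om^1_Y)$ and $\HH_1(\La)\cong H^1(Y,T_Y)$. Moreover,
\[
\tau=\dim\HH_0(\La)+\dim\HH_1(\La),\qquad\mu=2\dim\HH_0(\La)-t .
\]
\end{prop}
\begin{proof}
The morphism $f$ is the base change of a flopping contraction $Y'\to\Spec R'$ of finite type. As $M$ is locally free on $U$, Elkik's theorem \cite{Elkik} shows that it descends to an $R'$-module $M'$ after passing to an \'etale neighborhood of the singular point. The reflexive pullback of $M'$ to $Y'$ becomes $\cT$ on $Y$. After shrinking, it is therefore a tilting bundle, and its endomorphism algebra $A'$ has completion $A$. Completing a finitely generated projective bimodule resolution gives $\HH_n(A)=\HH_n(A')\ot_{R'}R$. By derived invariance and the HKR theorem \cite{BH}, we obtain isomorphisms of $R$-modules
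\[
\HH_n(A)\cong H^0(Y,\Om_Y^n)\oplus H^1(Y,\Om_Y^{n+1}).
\]
We compare torsion submodules with Proposition \ref{prop:split}. Since $\Om^2_Y\cong T_Y$, this gives the first statement.

The computation of $\tau$ is standard (cf.\ \cite{Fr}). By \cite{Sch} we have $\tau=\dim H^1(U,T_U)$. Let $C$ be the exceptional fiber. It has codimension two and $H^2(Y,T_Y)=0$, so there is an exact sequence
\[
0\to H^1(Y,T_Y)\to H^1(U,T_U)\to H^2_C(Y,T_Y)\to0 .
\]
The last term is dual to $H^1(Y,\Om^1_Y)$, which proves the formula for $\tau$. By Theorem \ref{thm:sequence} we have $\mu-\tau=\dim\HH_0(\La)-t-\dim\HH_1(\La)$. Adding the two formulas gives $\mu$.
\end{proof}

\begin{remark}\label{rem:correction}
In \cite[Section 3.2]{HK} it is stated that every volume form on $Y$ is exact as a differential form. By Theorem \ref{thm:qh}, this is true exactly when $R$ is quasi-homogeneous. The argument given there uses $\dim H^1(Y,\Om^1_Y)=t$, whereas this dimension is $\dim\HH_0(\La)$. For example, it is $n$ for the pagoda with $\La=k[x]/(x^n)$. Exactness in the sense of cyclic homology, which is what the construction of potentials requires, always holds.
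\end{remark}

\subsection{Classification of quasi-homogeneous simple flops}
For $n\geq1$, Reid's pagodas \cite{Reid} and Laufer's flops \cite{Laufer} are the small resolutions of
\[
uv=x^2-y^{2n}\qquad\text{and}\qquad u^2+v^2y=x(x^2+y^{2n+1}),
\]
respectively. The first pagoda is the Atiyah flop. These flops have lengths one and two, and their equations are weighted homogeneous. The contraction algebra of Laufer's flop is the Jacobi algebra of $x^2y+y^{2n+2}$ \cite{DW}.

\begin{theorem}\label{thm:simple}
Every quasi-homogeneous simple flop is a pagoda or one of Laufer's flops.
\end{theorem}
\begin{proof}
The normal bundle of the exceptional curve has type $(-1,-1)$, $(0,-2)$ or $(1,-3)$ \cite{Laufer}. In the first two cases the flop is a pagoda \cite{Reid}. In the third case $Q$ has two loops $x,y$. By Theorem \ref{thm:graded}, we may assume that $\La$ is the Jacobi algebra of a weighted homogeneous potential $w$, where $x$ and $y$ have weights $a\geq b>0$.

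We first show that $a+b>1/2$. Write $\partial_\alpha w=\sum_\beta\beta h_{\beta\alpha}$. By cyclic symmetry, $\partial_\beta w=\sum_\alpha h_{\beta\alpha}\alpha$. So we have a complex of right modules
\[
\La\xrightarrow{\ (x\ y)^T\ }\La^2\xrightarrow{\ (h_{\beta\alpha})\ }\La^2\xrightarrow{\ (x\ y)\ }\La\to k\to0 .
\]
Its last three free terms begin a projective resolution of $k$. The same holds for the analogous complex of left modules, whose free part is the $\La$-dual of the one displayed. The algebra $\La$ is self-injective \cite[Section 4.3]{HK}. Dualizing therefore shows that the displayed complex is exact, and that the kernel of its first map is the one-dimensional socle. Let $s\geq 0$ be the weight of the socle. The Hilbert series $p(z)$ of $\La$ satisfies
\[
p(z)\,(1-z^a-z^b+z^{1-a}+z^{1-b}-z)=1-z^{1+s}.
\]
Differentiating at $z=1$ gives $(2a+2b-1)\dim\La=1+s>0$, as claimed.

It follows that every cycle of weight $1$ has degree at most one in $x$ or in $y$, so it is determined by its commutative monomial. Property $(*)$ for the loop $x$, together with $a\geq b$ and $a+b>1/2$, shows that $x^3$ or $x^2y$ occurs in $w$. In particular $a\geq1/3$. There are three cases.

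\emph{Suppose that $a=b=1/3$.} Then $w$ is a binary cubic. It has distinct roots, since the abelianization of $\La$ is finite dimensional. So we may assume that $w=x^2y+y^3$.

\emph{Suppose that $a>1/3$.} Then $x^2y$ occurs in $w$. The only other possible terms are one monomial $xy^j$ and one monomial $y^m$. A homogeneous substitution $x\mapsto x+cy^{j-1}$ removes the first. After this substitution, the second occurs by $(*)$ for the loop $y$. So we may assume that $w=x^2y+y^m$.

\emph{Suppose that $a=1/3>b$.} Then $x^3$ occurs and $1/6<b<1/3$. By $(*)$ for $y$, we have $b\in\{1/4,2/9,1/5\}$. After rescaling, $w$ is $x^3+y^4$, $x^3+xy^3$ or $x^3+y^5$. The Jacobi algebras of the first and third are completed free products of truncated polynomial algebras, and are infinite dimensional. That of the second is infinite dimensional by \cite[Theorem 1.3 and Proposition 1.7]{BW}. So this case does not arise.

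Thus $w=x^2y+y^m$ with $m\geq3$. The algebra $\La$ is the quotient of the skew power series ring $k\langle\langle x,y\rangle\rangle/(xy+yx)$ by $x^2+my^{m-1}$. If $m$ is odd, this element is central, and the quotient is free of rank two over $k[[y]]$. Hence $m$ is even, and $\La$ is the contraction algebra of one of Laufer's flops. The contraction algebra determines $R$ by \cite{JKM}, which completes the proof.
\end{proof}

\end{document}
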